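\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\let\epsilon=\varepsilon
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\lp}{\mathrm{LP}}
\newcommand{\din}{\delta^{in}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}

\title{A Quasi-Polynomial Approximation Scheme for\\ Directed Steiner Tree on Minor-Free Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a quasi-polynomial time $(1+\epsilon)$-approximation for \textsc{Directed Steiner Tree} on graphs that exclude a fixed minor. To our knowledge, a constant factor was previously available only for quasi-bipartite instances, and the best ratio for planar instances with $k$ terminals was $O(\log k)$.

We also prove two polynomial-time results. For quasi-bipartite, $K_h$-minor-free instances, we improve the $O(h\sqrt{\log h})$-approximation of Friggstad and Mousavi to $3h+O(\log h)$ and show that the integrality gap of the cut-based relaxation is $\Theta(h)$. In the planar case their factor drops from $20$ to $13.5$. For arbitrary minor-free instances, we obtain a polylogarithmic approximation and integrality gap.
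\end{abstract}

\section{Introduction}
An instance of \textsc{Directed Steiner Tree} (DST) consists of a digraph $G=(V,E)$, edge costs $c(e)\ge0$, a root $r$, and terminals $X\subseteq V\setminus\{r\}$. The remaining vertices are \emph{Steiner} nodes. One asks for a cheapest edge set in which $r$ reaches all terminals. We write $n=|V|$ and $k=|X|$, and denote the optimal cost by $\opt$.

In general graphs, Charikar et al.~\cite{charikar} obtain an $O(k^\epsilon)$-approximation in polynomial time, and Grandoni, Laekhanukit, and Li \cite{gll} obtain $O(\log^2k/\log\log k)$ in quasi-polynomial time. A ratio of $O(\log^{2-\epsilon}n)$ is impossible under standard assumptions \cite{hk}. The natural relaxation, whose value we denote by $\lp$, is
\begin{equation}\label{lp}
\min\Big\{\sum_e c(e)x_e:\ x\ge0,\ \ x(\din(S))\ge1\ \text{ for all } S\subseteq V\setminus\{r\} \text{ with } S\cap X\ne\emptyset\Big\}.\tag{\textbf{Primal-LP}}
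\end{equation}
Here $\din(S)$ is the set of edges entering $S$. Its integrality gap can be polynomial in $n$ \cite{ll}.

An instance is \emph{quasi-bipartite} if its Steiner nodes are pairwise non-adjacent. For these instances the gap is $\Theta(\log k)$ \cite{fks}. Our starting point is the theorem of Friggstad and Mousavi \cite{fm} that, if the graph is also $K_h$-minor-free, a primal-dual algorithm finds a solution of cost $O(h\sqrt{\log h})\cdot\lp$. For planar graphs their bound is $20\cdot\lp$.

\subsection{Separators and Steiner Tree Problems}
Without the quasi-bipartite assumption, Friggstad and Mousavi \cite{fmplanar} used shortest-path separators to give an $O(\log k)$-approximation in planar digraphs, and asked for an extension to minor-free graphs. Chekuri et al.~\cite{cjkzz} bounded the planar integrality gap by $O(\log^2k)$. The method has since been applied to length-constrained problems, again in planar graphs \cite{cj,hhjk}.

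Undirected \textsc{Steiner Tree} has a PTAS in planar graphs \cite{bkm} and a quasi-polynomial time approximation scheme (QPTAS) in minor-free graphs \cite{ca}. Its node-weighted version has a constant-factor approximation in minor-free graphs \cite{dhk}.

The closest work in technique is that of Pilipczuk, van Leeuwen, and Wiese \cite{pvw} on planar packing and covering. Building on \cite{aw,hp,mp}, they sample from the optimal solution, guess a separator in the Voronoi diagram of the sample, and recurse. We adopt this plan. The new ingredients are a way to preserve directed reachability across the separator and a separator lemma that needs no embedding.

\subsection{Our contributions}
Our main result removes the quasi-bipartite assumption and brings the ratio down to $1+\epsilon$, at the price of quasi-polynomial time.

\begin{theorem}\label{thm:main}
For every fixed $h$ and every $0<\epsilon\le1$, DST on $K_h$-minor-free graphs has a deterministic $(1+\epsilon)$-approximation algorithm with running time $2^{O_h(\epsilon^{-4}\log^{14}(n/\epsilon))}$.
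\end{theorem}

Hence the problem is not APX-hard unless NP has quasi-polynomial time algorithms. It is NP-hard already for planar quasi-bipartite instances \cite{fm}. Theorem~\ref{thm:main} also gives a QPTAS for \textsc{Node-Weighted Steiner Tree} in minor-free graphs: bidirect the edges and let each cost the weight of its head.

In polynomial time, we prove the following two bounds.

\begin{theorem}\label{thm:polylog}
For every fixed $h$, a polynomial-time algorithm finds a solution of cost $O_h(\log n\cdot\log^3k)\cdot\lp$ for DST on $K_h$-minor-free graphs with $k\ge2$ terminals.
\end{theorem}

\begin{theorem}\label{thm:qb}
For DST on quasi-bipartite, $K_h$-minor-free graphs, a solution of cost at most $(3h+O(\log h))\cdot\lp$ can be found in polynomial time, with exponent independent of $h$. On quasi-bipartite planar graphs the cost is at most $13.5\cdot\lp$.
\end{theorem}

The dependence on $h$ in Theorem~\ref{thm:qb} is optimal up to a constant factor.

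\begin{theorem}\label{thm:gap}
The integrality gap of \eqref{lp} on quasi-bipartite, $K_h$-minor-free graphs is at least $(h-2)/4$.
\end{theorem}

We do not obtain a polynomial-time constant-factor approximation for arbitrary minor-free instances. That question remains open even in planar graphs.

\subsection{Organization of the paper}
Section~\ref{sec:prelim} proves the separator lemma. Section~\ref{sec:bad} explains why simply buying a separator fails. The approximation scheme is described in Section~\ref{sec:alg} and analyzed in Section~\ref{sec:analysis}. Sections~\ref{sec:polylog}, \ref{sec:qb}, and \ref{sec:gap} prove Theorems~\ref{thm:polylog}, \ref{thm:qb}, and \ref{thm:gap}.

\section{Preliminaries}\label{sec:prelim}
We assume that $h\ge5$, the instance is feasible, and no edge enters $r$. Minors, components, paths, and spanning forests refer to the underlying undirected graph, while \emph{dipaths} and reachability respect directions. A \emph{root path} in a rooted forest joins the root of a tree to a vertex of that tree.

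The \emph{torso} of a bag in a tree decomposition is the graph induced by the bag, with its intersection with each adjacent bag made into a clique. Let $\mathcal L(\lambda)$ be the minor-closed class of graphs in which, for all $j$, every minor of radius at most $j$ has treewidth at most $\lambda j$. These graphs exclude $K_{\lambda+2}$ as a minor. We use three known results.

\begin{theorem}[Grohe \cite{grohe}]\label{thm:grohe}
For every $h$ there are $\lambda,\mu\ge1$ such that every $K_h$-minor-free graph has a tree decomposition in which each torso belongs to $\mathcal L(\lambda)$ after deleting at most $\mu$ vertices. For fixed $h$, it can be computed in polynomial time.
\end{theorem}

\begin{theorem}[Demaine and Hajiaghayi \cite{dh}]\label{thm:grid}
A $K_h$-minor-free graph of treewidth $t$ has a $g\times g$ grid minor with $g=\Omega_h(t)$.
\end{theorem}

\begin{theorem}[Thomason \cite{thomason}]\label{thm:density}
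There is an integer $d=O(h\sqrt{\log h})$ such that every simple $K_h$-minor-free graph on $N$ vertices has at most $dN$ edges.
\end{theorem}

Given weights $w:V\to\mathbb R_{\ge0}$, call a vertex set \emph{large} if its weight exceeds $w(V)/2$. In the next lemma, the forest is arbitrary and may be chosen after $A$.

\begin{lemma}[Path separators]\label{lem:sep}
For every $h$ there is an integer $a\ge1$ with the following property. Let $G$ be a vertex-weighted $K_h$-minor-free graph on at most $N$ vertices, and let $\ell=\lfloor\log_2N\rfloor+1$. There is a set $A$ of at most $a$ vertices such that, if $G-A$ has a large component $W$ and $\mathcal T$ is a spanning forest of $W$ with at most $m$ rooted trees, then deleting at most $a\ell^{3/2}\sqrt m$ root paths of $\mathcal T$ from $G-A$ leaves no large component.

If $m=1$, then $a\ell$ root paths suffice, and for fixed $h$ both $A$ and the paths can be found in polynomial time.
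\end{lemma}
\begin{proof}
Take the decomposition of Theorem~\ref{thm:grohe}. Like every tree decomposition, it has a bag $\beta$ such that $G-\beta$ has no large component. Choose $A\subseteq\beta$ with $|A|\le\mu$ so that the torso of $\beta$ minus $A$ is a graph $\Gamma\in\mathcal L(\lambda)$. The neighbours of any component of $G-\beta$ form a clique in the torso. Therefore, if $C$ is connected in $G-A$, then $C\cap\beta$ is connected in $\Gamma$ or empty.

Partition the vertices of $\mathcal T$ into heavy paths \cite{st}. Each heavy path lies in a root path, and each root path meets at most $\ell$ heavy paths. Obtain $Q$ from $\Gamma[W\cap\beta]$ by contracting $P\cap\beta$ for every heavy path $P$ that meets $\beta$. For connected $C\subseteq W$, the set $\widehat C$ of heavy paths meeting $C\cap\beta$ is connected in $Q$ or empty. In particular, $Q$ is a connected graph in $\mathcal L(\lambda)$.

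We first bound the treewidth of $Q$. A path in $\mathcal T$ meets at most $2\ell$ heavy paths, so vertices of $Q$ from the same tree are at distance less than $2\ell$. If $m=1$, the treewidth is thus at most $2\lambda\ell$.

In general, choose one vertex of $Q$ from each tree that meets $\beta$. Since $Q$ is connected, the chosen vertices can be ordered so that each one after the first is at distance less than $4\ell$ from an earlier one. Hence they lie in a connected set $Y$ with $|Y|\le4\ell m$. Contracting $Y$ gives a graph of radius at most $2\ell$, so $Q-Y$ has treewidth at most $t=2\lambda\ell$. A grid minor of side $(t+1)(\lfloor\sqrt{|Y|}\rfloor+1)$ would contain more than $|Y|$ disjoint subgrids of side $t+1$. The model of one of them would avoid $Y$, which is impossible. By Theorem~\ref{thm:grid}, $Q$ has treewidth $O_h(\ell^{3/2}\sqrt m)$.

Fix a tree decomposition of $Q$ of this width. Suppose that, for every bag $B$, deleting $A$ and the heavy paths in $B$ from $G$ leaves a large component $C_B$. Then $C_B$ lies in $W$ and meets $\beta$, so $\widehat C_B$ is nonempty, connected, and disjoint from $B$. Large sets intersect, so $\widehat C_B\cup\widehat C_{B'}$ is connected for all $B,B'$. By the Helly property of subtrees, some bag meets every $\widehat C_B$, a contradiction. Thus some bag leaves no large component, and we extend its heavy paths to root paths.

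For the algorithmic claim, find $A$ by enumeration, using a membership test for $\mathcal L(\lambda)$ \cite{rs}. A tree decomposition of width $O(t)$ of a graph of treewidth $t$ can be found in time $2^{O(t)}N^{O(1)}$ \cite{rs}. This is polynomial when $t=O_h(\ell)$. Finally, try every bag.
\end{proof}

\section{Buying a separator and a bad example}\label{sec:bad}
The planar algorithm of \cite{fmplanar} buys separating dipaths that start at $r$. These can cost as much as $\opt$. To make them cheap, one would like to start them at nearby vertices of the optimal solution, and leave it to the subproblems to reach those vertices.

This can create circular dependencies. Suppose the optimal solution contains the dipath $r,v_1,\dots,v_t,p$, while the separator is the dipath $p,v_t,\dots,v_1$. If the subproblems may use separator vertices as sources, the one responsible for $p$ is content with the edge $(v_t,p)$. Then nothing connects $p$ to $r$. Guessing the order of all crossings is too expensive, since $t$ can be large.

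We instead cut the optimal solution into small pieces and order them so that ancestors come first. In the Voronoi diagram, a site is handicapped according to the position of its piece in this order. We will see that the pieces crossing a separator path then fall into two groups. One group is so small that both subproblems can pay for it. The pieces in the other group come later than the start of the path, and cross only a short directed initial segment of it. They can use that segment safely.

\section{Our algorithm}\label{sec:alg}
\paragraph{Unit costs.} The case $\opt=0$ is trivial. Otherwise, try every value for the largest edge cost $c^*$ in an optimal arborescence, and delete all more expensive edges. With $\xi=\epsilon c^*/n$, replace each edge $e$ by a dipath of $\lfloor c(e)/\xi\rfloor+1$ unit-cost edges. The new graph is $K_h$-minor-free and has $N=O(n^3/\epsilon)$ vertices. Its optimum is at most $(1+\epsilon)\opt/\xi$, and a solution with $s$ edges gives an original solution of cost at most $\xi s$.

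After rescaling $\epsilon$, it therefore suffices to treat unit costs. In this section and the next, $G$ is the new graph. With $a$ and $\ell$ as in Lemma~\ref{lem:sep}, set
\[
M=\lceil112a\ell^3/\epsilon\rceil^2,\qquad z=a\ell^2\sqrt M,\qquad \delta=\frac{7z}{M}\le\frac{\epsilon}{16\ell}.
\]

\begin{definition}[Subproblem]
A subproblem $I=(Y,\Pi,J)$ consists of a set $Y\subseteq X$, a sequence $\Pi=(p_1,\dots,p_b)$ of vertices called \emph{portals} (repetitions are allowed), and a set $J\subseteq\{1,\dots,b\}$. Its \emph{demands} are the pairs $(t,\infty)$ for $t\in Y$ and $(p_j,j)$ for $j\in J$. An edge set \emph{solves} $I$ if, for every demand $(v,j)$, it contains a dipath to $v$ from some $p_i$ with $i<j$. The minimum size of such a set is $\opt(I)$.
\end{definition}

The DST instance is the subproblem $(X,(r),\emptyset)$.

\paragraph{Candidate sides.} Let $A\subseteq V$ and let $W$ be a component of $G-A$. For adjacent $u,v\in W$, a step from $u$ to $v$ has \emph{length} $M$ if $(u,v)\in E$, and length $2N$ otherwise. Let $d_W$ be the resulting finite, asymmetric distance within $W$.

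A \emph{site} is a pair $(p,\sigma)$ with $p\in W$ and $\sigma\in\{0,\dots,N\}$. Given a nonempty set of sites, add a new vertex with an edge of length $\sigma$ to $p$ for each site $(p,\sigma)$. Compute a shortest-path tree from the new vertex, using a fixed tie-breaking rule, and then delete that vertex. The result is the \emph{Voronoi forest} of the sites. It spans $W$ and has at most one tree per site.

Let $\mathcal U$ be the family of all sets $U$ obtained as follows.
\begin{enumerate}
\item Choose $A$ with $|A|\le a$.
\item Either let $Z=A$, or choose a component $W$ of $G-A$, at most $M\ell$ sites in it, and at most $z$ root paths of their Voronoi forest, and let $Z$ be the union of $A$ and these paths.
\item List the components of $G-Z$ by their smallest vertex, and let $U$ be the union of an initial segment of the list.
\end{enumerate}
A root path is determined by its last vertex, so $\mathcal U$ can be enumerated in time $N^{O(M^2)}$.

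\begin{definition}[Split]
To split $I=(Y,\Pi,J)$, choose $U\in\mathcal U$ and insert at most $2M^2$ new portals into $\Pi$, obtaining $\Pi'=(p'_1,\dots,p'_{b'})$. Let $J'$ consist of the positions in $\Pi'$ of the new portals and of the old portals indexed by $J$. Both resulting subproblems $I_1,I_2$ have portal sequence $\Pi'$. Each demand $(v,j)$ of $(Y,\Pi',J')$ goes to $I_1$ if $v\in U$, and to $I_2$ otherwise.
\end{definition}

\begin{lemma}\label{lem:combine}
If $F_1$ solves $I_1$ and $F_2$ solves $I_2$, then $F_1\cup F_2$ solves $I$.
\end{lemma}
\begin{proof}
In $F_1\cup F_2$, each new portal is reachable from an earlier portal. By induction on its position, it is reachable from an earlier old portal. Thus any demand served from a new portal is also served from an old portal that comes earlier still.
\end{proof}

\paragraph{The procedure $\textsc{Solve}(I,d)$.}
\begin{enumerate}
\item Record every edge set of size less than $M^2$ that solves $I$.
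\item If $d>0$, then for every split $(I_1,I_2)$ of $I$, record $\textsc{Solve}(I_1,d-1)\cup\textsc{Solve}(I_2,d-1)$, provided both calls succeed.
\item Return a smallest recorded set, or fail if there is none.
\end{enumerate}
If $N\le M^2$, step 1 alone solves the DST instance optimally. Otherwise we return $\textsc{Solve}((X,(r),\emptyset),4\ell)$.

\section{The analysis}\label{sec:analysis}
The main task is to show that a good split exists.

\begin{lemma}\label{lem:split}
If $I$ is solvable and $q=\opt(I)\ge M^2$, then some split satisfies
\[
\opt(I_1)+\opt(I_2)\le(1+2\delta)q\qquad\text{and}\qquad\max\{\opt(I_1),\opt(I_2)\}\le\tfrac45q.
\]
\end{lemma}

Fix an optimal solution $F$ of $I=(Y,\Pi,J)$. Let $D=\lfloor q/M^2\rfloor$, so that $q/D\le2M^2$.

\subsection{Cutting the solution into pieces}
\begin{claim}\label{cl:pieces}
We have $q<N$. Moreover, one can insert at most $2M^2$ portals into $\Pi$ and partition $F$ into arborescences $P_1,\dots,P_{b'}$, called \emph{pieces}, with the following properties. Each $P_i$ is rooted at $p'_i$ and has at most $2D$ edges. For every demand $(v,j)$ of $(Y,\Pi',J')$, the vertex $v$ lies in some $P_i$ with $i<j$.
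\end{claim}
\begin{proof}
Let $V_i$ be the set of vertices reachable in $F$ from $p_i$ but from no earlier portal. If $V_i\ne\emptyset$, then $F$ contains an arborescence $T_i$ rooted at $p_i$ with vertex set $V_i$. Otherwise let $T_i$ be the single vertex $p_i$. The union of the $T_i$ solves $I$, so by optimality it equals $F$. As the $V_i$ are disjoint, $q<N$.

While $T_i$ has at least $D$ edges, take a deepest vertex $v$ whose subtree has at least $D$ edges. Each branch at $v$, meaning a child's subtree together with the edge to it, has at most $D$ edges. So some union of branches has between $D$ and $2D$ edges. Remove it as a piece rooted at $v$, keeping $v$ in the tree. What finally remains of $T_i$ is a piece rooted at $p_i$.

List the pieces of $T_1$, then those of $T_2$, and so on. Within $T_i$, list the remainder first and the removed pieces in reverse order of removal. The roots of the at most $q/D$ removed pieces are the new portals, and each lies in an earlier piece. For an old demand $(v,j)$, we have $v\in V_i$ for some old index $i<j$, which gives the claim for that demand.
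\end{proof}

Let $\sigma_i\le q$ be the total number of edges in $P_1,\dots,P_{i-1}$.

\subsection{Choosing the separator}
Let $w(v)$ be the number of edges of $F$ entering $v$, so $w(V)=q$. Take $A$ from Lemma~\ref{lem:sep}. If $G-A$ has no large component, let $Z=A$. Otherwise let $W$ be the large component.

A \emph{fragment} of $P_i$ is a component $O$ of $P_i-A$ that lies in $W$. It is an arborescence with some root $p_O$. Its \emph{weight} is the number of edges of $P_i$ whose head is in $O$. The weights of all fragments sum to $w(W)\in(q/2,q]$. We associate with $O$ the site $(p_O,\sigma_i)$ and the function $f_O(v)=\sigma_i+d_W(p_O,v)$. Since $O$ has at most $2D$ edges,
\begin{equation}\label{eq:near}
f_O(u)\le\sigma_i+2DM\le\sigma_i+2q/M\qquad\text{for all }u\in O.
\end{equation}

\begin{claim}\label{cl:net}
There is a nonempty set $\mathcal S$ of at most $M\ell$ fragments such that, for every $v\in W$, the fragments $O$ with $f_O(v)<\min_{O'\in\mathcal S}f_{O'}(v)$ have total weight at most $q/M$.
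\end{claim}
\begin{proof}
For each $v$, sort the fragments by $f_O(v)$ and take the shortest prefix of weight more than $q/M$. It suffices that $\mathcal S$ meets all these prefixes. Draw $M\ell$ fragments independently, with probabilities proportional to weight. Some prefix is missed with probability at most $N(1-1/M)^{M\ell}\le Ne^{-\ell}<1$.
\end{proof}

Apply Lemma~\ref{lem:sep} to the Voronoi forest of the sites of $\mathcal S$. It gives at most $a\ell^{3/2}\sqrt{M\ell}=z$ root paths. Let $Z$ be their union with $A$.

In either case, every component of $G-Z$ has weight at most $q/2$. Let $U$ be the union of the longest initial segment of components with weight at most $3q/4$. Either it includes all components or its weight exceeds $q/4$. Thus $U\in\mathcal U$ and
\begin{equation}\label{eq:balance}
w(U)\le3q/4,\qquad w(V\setminus(U\cup Z))\le3q/4.
\end{equation}

\subsection{Paying for the separator}
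\begin{definition}
An edge set $S$ \emph{secures} a vertex $u$ if, for every piece $P_i$ containing $u$, there is a dipath in $S$ to $u$ from some $p'_{i'}$ with $i'\le i$.
\end{definition}

For each vertex of $A$ that lies in a piece, take the first such piece, and let $S_A$ be the union of these pieces. Then $S_A$ secures all of $A$, and $|S_A|\le2aD\le aq/M$.

\begin{claim}\label{cl:secure}
For every root path $R$ of the Voronoi forest, there is a set $S_R$ of at most $6q/M$ edges such that $S_A\cup S_R$ secures all vertices of $R$.
\end{claim}
\begin{proof}
Suppose $R$ ends at $v$ and starts at the site of $O^*\in\mathcal S$, a fragment of $P_j$. Then $R$ is a shortest path from $p_{O^*}$ to $v$, and $O^*$ minimizes $f_O(v)$ over $\mathcal S$. Put three groups of edges into $S_R$.
\begin{enumerate}
\item[(i)] For each fragment $O$ with $f_O(v)<f_{O^*}(v)$, the edges of its piece with head in $O$. By Claim~\ref{cl:net}, these number at most $q/M$.
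\item[(ii)] The longest initial segment $R_0$ of $R$ with length at most $2q$. Since $2q<2N$, it is a dipath of $G$ with at most $2q/M$ edges.
\item[(iii)] All pieces $P_i$ with $i\le j$ and $\sigma_i\ge\sigma_j-2q/M$. They have at most $2q/M+2D\le3q/M$ edges in total.
\end{enumerate}

Let $u\in R$ lie in $P_i$, and let $O$ be the fragment of $P_i$ containing $u$. First suppose $f_O(v)<f_{O^*}(v)$. Then group (i) contains a dipath to $u$ from $p'_i$ or from a vertex of $A\cap V(P_i)$. The latter vertex is secured by $S_A$, so we are done.

Now suppose $f_O(v)\ge f_{O^*}(v)$. Let $s$ be the length of $R$ from $u$ to $v$. Then $f_O(v)\le f_O(u)+s$ and $f_{O^*}(v)=f_{O^*}(u)+s$, so $f_{O^*}(u)\le f_O(u)$. By \eqref{eq:near},
\[
\sigma_j+d_W(p_{O^*},u)\le\sigma_i+2q/M\le2q.
\]
It follows that $u\in R_0$ and $\sigma_i\ge\sigma_j-2q/M$. If $i\le j$, then group (iii) contains $P_i$, and so $p'_i$ reaches $u$. If $i>j$, then $p'_j$ reaches $p_{O^*}$ through $P_j$, which is in group (iii), and then reaches $u$ along $R_0$.
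\end{proof}

\subsection{Putting everything together}
\begin{proof}[Proof of Lemma~\ref{lem:split}]
Let $S$ be the union of $S_A$ and the sets $S_R$ for the root paths forming $Z$. It secures all of $Z$, and $|S|\le(a+6z)q/M\le\delta q$. Split $I$ using $\Pi'$ and $U$, and define
\[
F_1=S\cup\{e\in F:\text{the head of $e$ is in }U\},\qquad F_2=S\cup\{e\in F:\text{the head of $e$ is not in }U\cup Z\}.
\]
Let $(v,j)$ be a demand of $I_s$. By Claim~\ref{cl:pieces}, $v\in P_i$ for some $i<j$. Consider the dipath in $P_i$ from $p'_i$ to $v$. Let $u$ be its last vertex in $Z$, or $u=p'_i$ if it avoids $Z$. Then $S$ contains a dipath, possibly trivial, to $u$ from a portal of index at most $i$. Every edge after $u$ has its head in the component of $G-Z$ containing $v$, and so belongs to $F_s$. Hence $F_s$ solves $I_s$.

Finally, $|F_1|+|F_2|\le q+2|S|\le(1+2\delta)q$. By \eqref{eq:balance}, $|F_s|\le(3/4+\delta)q\le4q/5$.
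\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:combine}, every set returned by \textsc{Solve} solves its subproblem. We claim that if $\opt(I)<M^2(5/4)^d$, then $\textsc{Solve}(I,d)$ returns at most $(1+2\delta)^d\opt(I)$ edges. If $\opt(I)<M^2$, this follows from step 1. Otherwise $d>0$, and it follows by induction from the split in Lemma~\ref{lem:split}.

Since $(5/4)^{4\ell}>N$, the initial call achieves ratio $(1+2\delta)^{4\ell}\le e^{\epsilon/2}\le1+\epsilon$.

When we recurse, $M^2<N$, so portal sequences have length at most $1+8\ell M^2=N^{O(1)}$. Each call therefore considers $N^{O(M^2)}$ edge sets and splits. The total time is $N^{O(M^2\ell)}=2^{O_h(\epsilon^{-4}\ell^{14})}$.
\end{proof}

\section{Rounding the LP on minor-free graphs}\label{sec:polylog}
We now combine Lemma~\ref{lem:sep} with the directed layering of Thorup \cite{thorup}. As in \cite{cjkzz}, the recursion discards long flow paths and rescales the fractional solution.

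\begin{proof}[Proof of Theorem~\ref{thm:polylog}]
Let $\gamma=2+\lceil\log_{4/3}k\rceil$. A recursive call receives terminals $Y$, current costs $c$, and a fractional solution $x$ for $Y$ of cost $L$. If $|Y|=1$, it buys a shortest dipath, of cost at most $L$.

Otherwise, call a dipath \emph{short} if it costs at most $\gamma L$. For each $t\in Y$, the vector $x$ supports a unit $r$--$t$ flow. By Markov's inequality, short dipaths carry at least $1-1/\gamma$ of it. Let $G'$ consist of the vertices within distance $\gamma L$ of $r$ and the edges between them of cost at most $\gamma L$. Apply Lemma~\ref{lem:sep} to $G'$, with weight $1$ on $Y$ and $0$ elsewhere. If $G'-A$ has no large component, put $Z=Z_0=A$ and $E_0=\emptyset$. Otherwise define these sets from the large component $W$ as follows.

\emph{Layers.} Layer $0$ is any one vertex of $W$. Layer $j\ge1$ consists of the new vertices joined to earlier layers by a short dipath in $W$, directed away from those layers if $j$ is odd and towards them if $j$ is even. The layers exhaust $W$. Their shortest-path forests form a spanning tree of $W$, each of whose root paths meets each layer in at most one short dipath. Lemma~\ref{lem:sep} gives $O_h(\log n)$ separating root paths of this tree.

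If the lowest layer on a short dipath of $W$ is $j$, then the whole dipath lies in layers $j,j+1,j+2$. Let \emph{block} $b$ be the union of layers $2b$ and $2b+1$; blocks outside the range are empty. Every short dipath of $W$, and in particular every edge, lies within two consecutive blocks.

\emph{The separator.} Choose $b$ so that the blocks before $b$ contain at most $|Y|/2$ terminals, and likewise those after $b$. By averaging, there is $i\in[b-\gamma,b-1]$ such that the edges with head in blocks $i-1,i,i+1$ have fractional cost at most $3L/\gamma$. Choose $i'\in[b+1,b+\gamma]$ in the same way. Let $E_0$ be the union of these two edge sets.

Let $Z_0$ consist of $A$ and the vertices of the separating root paths strictly between blocks $i$ and $i'$. Let $Z$ consist of $Z_0$ and blocks $i,i'$. No component of $G'-Z$ is large: a component inside $W$ lies before block $i$, lies after block $i'$, or lies between them and avoids the root paths.

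\emph{The recursion.} The set $Z_0$ is covered by $O_h(\gamma\log n)$ short dipaths. Buy each of them, together with a shortest dipath from $r$ to its first vertex. This costs $O_h(\gamma^2\log n)\cdot L$. Reset the costs of the bought edges to zero.

Group the components of $G'-Z$ and the individual vertices of $Z$ into two sets $U_1,U_2$, each containing at most $3|Y|/4$ terminals. Define $x^s$ to be $1$ on bought edges, $x/(1-1/\gamma)$ on the other edges that lie in $E_0$ or have their head in $U_s$, and $0$ elsewhere. Recurse on $Y\cap U_s$ and $x^s$ for $s=1,2$.

To see that $x^s$ is feasible, take a short flow path to $t\in Y\cap U_s$. Consider its suffix after its last vertex in $Z_0\cup\{r\}$. If the suffix meets block $i$ or $i'$, all its edges are in $E_0$. Otherwise their heads all lie in the component of $G'-Z$ containing $t$. Now any set that contains $t$ but not $r$ is either entered by a bought edge or disjoint from $Z_0$. In the latter case it is entered by every such suffix. Hence its constraint holds.

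The costs of $x^1$ and $x^2$ sum to at most $L(1+6/\gamma)/(1-1/\gamma)$. There are $O(k)$ calls in at most $\gamma$ levels, so the values of $L$ at each level sum to $O(\lp)$. The total cost is $O_h(\gamma^3\log n)\cdot\lp$.
\end{proof}

\section{Quasi-bipartite instances}\label{sec:qb}
The algorithm in this section follows \cite{fm} in growing moats and in treating edges that enlarge a moat separately from edges that kill one. We change two things. First, Steiner nodes with a large LP value are made terminals. Second, edges that kill moats are bought by a greedy rule, in the spirit of \cite{jms}. The high-degree side of the relevant bipartite minor then contributes only a harmonic number.

\subsection{Sparsity of bipartite minors}
Call $G$ \emph{$(\rho,\eta)$-sparse} if, in every simple bipartite minor with sides $\mathcal A$ and $\mathcal B$, the edges can be coloured so that each vertex of $\mathcal A$ meets at most $\rho$ red edges and each vertex of $\mathcal B$ meets at most $\eta$ blue edges. The next proof uses a standard contraction argument; see, e.g., \cite{ekkos}.

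\begin{lemma}\label{lem:sparse}
Planar graphs are $(2,2)$-sparse. With $d$ as in Theorem~\ref{thm:density}, $K_h$-minor-free graphs are $(h-2,d(d+1))$-sparse.
\end{lemma}
\begin{proof}
Every subgraph of a simple bipartite planar graph has at most twice as many edges as vertices. By Hall's theorem, the edges can be assigned to their endpoints with at most two per vertex. This gives the first claim.

For the second, by induction it suffices to find a vertex of $\mathcal A$ of degree at most $h-2$, or one of $\mathcal B$ of degree at most $d(d+1)$. Suppose all vertices of $\mathcal A$ have degree at least $h-1$. Process them in turn. Each has two currently non-adjacent neighbours, as otherwise we have a $K_h$ minor, and we replace it by an edge between those neighbours. This produces a simple minor on $\mathcal B$ with $|\mathcal A|$ edges, so $|\mathcal A|\le d|\mathcal B|$. The bipartite graph thus has at most $d(|\mathcal A|+|\mathcal B|)\le d(d+1)|\mathcal B|$ edges, which gives the required vertex of $\mathcal B$.
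\end{proof}

\subsection{The algorithm}
Let $G$ be quasi-bipartite and $(\rho,\eta)$-sparse. Put $H_\eta=\sum_{j=1}^\eta1/j$ and $\theta=1/(\rho+1+H_\eta)$. Compute an optimal solution $x$ of \eqref{lp}. A Steiner node $s$ is \emph{promoted} if $x(\din(\{s\}))\ge\theta$, and \emph{light} otherwise. Let $X^+$ consist of the terminals and the promoted nodes. All of $X^+$ is reachable from $r$ in $G$.

Given a set $F$ of bought edges, a \emph{core} is a strongly connected component of $(V,F)$ that meets $X^+$ and is not reachable from any vertex of $X^+\cup\{r\}$ outside it. Its \emph{moat} is the set of vertices that reach it in $F$. By quasi-bipartiteness, a moat consists of its core and some light nodes, each with no entering edge of $F$ and with an edge of $F$ into the core. In particular, a vertex of a core lies in no other moat.

The number of cores equals the minimum number of vertices of $X^+$ that, together with $r$, reach all of $X^+$ in $F$. So it never increases as $F$ grows.

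For $e=(u,v)$, let $\mathcal C_e$ be the set of cores whose moat $e$ enters. Call $e$ \emph{paid} if some core in $\mathcal C_e$ contains $v$ or reaches $u$ in $F$. Such a core is a \emph{witness} for $e$. Set $\kappa_e=|\mathcal C_e|-1$ if $e$ is paid, and $\kappa_e=|\mathcal C_e|$ otherwise. Note that $\kappa_e=0$ if $v$ lies in $X^+$ or in a core.

Buying $e$ reduces the number of cores by at least $\kappa_e$. Indeed, if $\kappa_e\ge1$, then $u\in X\cup\{r\}$. Hence $u$ is reachable from $r$, from a core outside $\mathcal C_e$, or from a witness. After the purchase, $u$ reaches all cores in $\mathcal C_e$.

\paragraph{Growth phase.} Start with $F=\emptyset$ and increase the time $\tau$ from $0$. Each edge $e$ has a bucket of size $c(e)$, which fills at rate one whenever $e$ is paid. Buy edges one at a time, updating the cores after each purchase, whenever
\begin{enumerate}
\item[(a)] $e$ is paid and its bucket is full, or
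\item[(b)] $\kappa_e\ge1$ and $c(e)\le\kappa_e\tau$.
\end{enumerate}
Stop when no core remains. Every moat has an entering edge in $G$, so a next purchase always occurs, and its time is easy to compute.

\paragraph{Pruning.} Examine the bought edges in reverse order, and delete each one that is not needed for $r$ to reach $X^+$. Return the remaining set $\overline F$.

\subsection{Counting the paid edges}
Let $F_\tau$ be the set of bought edges and $\nu(\tau)$ the number of cores at time $\tau$. Put $\Phi=\int\nu(\tau)\,d\tau$. We ignore the finitely many times at which a purchase occurs. The next lemma is the analogue of the bound on expansion edges in \cite{fm}, with a different proof.

\begin{lemma}\label{lem:count}
At any time $\tau$, at most $2\nu(\tau)$ edges of $\overline F$ are paid.
\end{lemma}
\begin{proof}
Let $F^*=\overline F\cup F_\tau$. Paid edges lie outside $F_\tau$. When an edge $e\in\overline F\setminus F_\tau$ was examined during pruning, all of $F^*$ was present. So some vertex of $X^+$, and hence some core at time $\tau$, is unreachable from $r$ in $F^*-e$.

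Search from $r$ as follows. First reach everything that $r$ reaches in $F_\tau$. Then repeatedly pick an edge of $\overline F\setminus F_\tau$ leaving the reached set, and reach everything that its head reaches in $F_\tau$. Every edge of $\overline F\setminus F_\tau$ is picked, since each is indispensable.

For each paid edge $e\in\overline F$, fix a witness $C(e)$. This core has been reached by the end of the step that picks $e$. Call $e$ \emph{early} if $C(e)$ is first reached in that step, and \emph{late} otherwise. Each core is the witness of at most one early edge.

If $e$ is late, its head is not in $C(e)$, so $C(e)$ reaches its tail in $F_\tau$. Among the cores unreachable from $r$ in $F^*-e$, let $B(e)$ be one that the search reaches first. It remains to show that $B(\cdot)$ is injective on late edges.

Suppose $B(e)=B(e')=B$, where $e$ is picked before $e'$. The search reaches $B$ along a dipath whose edges outside $F_\tau$ appear in the order they were picked. This dipath contains $e'$, and its part after $e'$ avoids $e$. Since $e'$ is late, $C(e')$ is reached strictly before $B$. By the choice of $B(e)$, the core $C(e')$ is reachable from $r$ in $F^*-e$. From $C(e')$ we can follow $F_\tau$ to $e'$, and then the rest of the dipath to $B$. So $B$ is reachable in $F^*-e$, a contradiction.
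\end{proof}

\subsection{Putting the bounds together}
\begin{proof}[Proof of Theorem~\ref{thm:qb}]
An edge bought by rule (a) costs the total time for which it was paid. By Lemma~\ref{lem:count}, such edges of $\overline F$ cost at most $2\Phi$ in total. An edge bought by rule (b) at time $\tau$ costs at most $\tau$ times the resulting drop in $\nu$. These edges cost at most $\Phi$ in total. Thus $c(\overline F)\le3\Phi$.

To bound $\Phi$, fix $\tau$. Form the bipartite graph that joins each core to the light nodes in its moat outside the core. This is a minor of $G$. Colour it as in the definition of sparsity, with the cores as $\mathcal A$. A core \emph{keeps} each edge entering its moat, except those whose head is joined to the core by a red edge.

If a core contains an original terminal, its kept edges have $x$-value at least $1-\rho\theta=(1+H_\eta)\theta$. Any other core is a single promoted node and equals its moat, so its kept edges have $x$-value at least $\theta$ and all enter $X^+$.

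Put $\omega_e=1/\theta$ if the head of $e$ is in $X^+$, and $\omega_e=1/((1+H_\eta)\theta)$ otherwise. For every core, the sum of $\omega_ex_e$ over its kept edges is then at least $1$. An edge into a core is kept by at most one core, and is paid if it is kept. Any other edge $e$ is kept by at most $\min\{|\mathcal C_e|,\eta\}$ cores. Therefore
\[
\nu(\tau)\le\sum_e\omega_ex_e\big(\mathbf 1[e\text{ is paid}]+\min\{\kappa_e,\eta\}\big).
\]
By rule (a), $e$ is paid for total time at most $c(e)$. By rule (b), $\kappa_e\ge j\ge1$ is possible only when $\tau<c(e)/j$. Hence $\min\{\kappa_e,\eta\}$ integrates to at most $H_\eta c(e)$, and it vanishes if the head of $e$ is in $X^+$. So each edge contributes at most $c(e)x_e/\theta$ to $\Phi$, and
\[
c(\overline F)\le3(\rho+1+H_\eta)\cdot\lp.
\]
By Lemma~\ref{lem:sparse}, the factor is $3h+O(\log h)$ for $K_h$-minor-free graphs and $3(3+\frac32)=13.5$ for planar graphs.
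\end{proof}

\section{A lower bound on the integrality gap}\label{sec:gap}
\begin{proof}[Proof of Theorem~\ref{thm:gap}]
We use a standard \textsc{Set Cover} example. Take $m=h-2$ Steiner nodes, each with an edge of cost $1$ from $r$, and let $t=\lceil m/2\rceil$. For every set of $t$ Steiner nodes, add a terminal with a zero-cost edge from each node in the set.

The Steiner nodes form a vertex cover of size $h-2$. In a model of $K_h$, two branch sets would avoid this cover. They would be single non-adjacent vertices, which is impossible. So the graph is $K_h$-minor-free.

Setting $x_e=1/t$ on all edges gives a fractional solution of cost $m/t$. An integral solution can omit at most $t-1$ of the edges leaving $r$, so it costs at least $m-t+1$. The gap is at least $t(m-t+1)/m\ge m/4$.
\end{proof}

\end{document}
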